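\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,longtable}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{note}[theorem]{Note}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\def\1{\bar1}\def\2{\bar2}\def\3{\bar3}
\newcommand{\head}[2]{\hline\multicolumn{4}{l}{\rule{0pt}{11pt}$#1$,\quad $\kappa=(#2)$}\\*}
\newcommand{\row}[4]{\ensuremath{#1}&\ensuremath{#2}&\ensuremath{#3}&\ensuremath{#4}\\}

\begin{document}
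\title{Special Spines and New Surfaces with $p_g=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We give a combinatorial criterion, a form of nonnegative integral curvature, for a special polyhedron to be the dual complex of a degeneration of surfaces of general type. We verify it for minimal spines of all lens spaces $L(p,q)$ of Matveev complexity $c=3,4$ and of two quaternionic space forms. The resulting surfaces have $p_g=0$, $K^2=c$, and the fundamental group of the $3$-manifold. In particular $\ZZ/11$ occurs with $K^2=3$, and $\ZZ/17$, $\ZZ/19$, $\ZZ/21$ occur with $K^2=4$.
\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a \textbf{special polyhedron}. This is a finite connected $2$-dimensional cell complex in which the link of a point is a circle on a face, a theta graph on an edge, and the complete graph $K_4$ at a vertex \cite{Ma}. Denote by $V$ the number of vertices and by $E$ the set of edges, so $|E|=2V$. A \emph{side} of a face is one passage of its boundary along an edge. Every edge carries three sides, so $P$ admits no elementary collapse. We assume throughout that every face has at least three sides.

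\begin{definition}
For each vertex $v$ take a plane $\Pi_v=\PP^2$ with four general lines, indexed by the four germs of edges at $v$. Their six intersection points correspond to the six corners of faces at $v$. For each edge $e$, identify the two lines indexed by its ends, matching the three marked points according to the three sides on $e$. Denote the resulting surface by $X_P$.
\end{definition}

Soukhanov \cite{So} proposed to look for surfaces with $p_g=q=0$ by smoothing surfaces with non-collapsible dual complexes, and treated the dunce hat. He asked for a smoothing condition that can be checked in general, and for control of the fundamental group. He also asked for an integral notion of positive curvature that singles out finitely many complexes. We supply all three for special polyhedra.

The main examples are the dual $2$-skeleta of triangulated closed $3$-manifolds $M$. The \emph{complexity} $c(M)$ of the manifolds below is the least number of tetrahedra in a (not necessarily simplicial) triangulation. The dual skeleton of such a triangulation is a \emph{minimal spine}. Write $Q_{4k}$ for the dicyclic group of order $4k$.

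\begin{theorem}\label{A}
Let $M$ be one of the manifolds
\[
\begin{array}{ll}
c=3:& L(6,1),\ L(9,2),\ L(10,3),\ L(11,3),\ L(12,5),\ L(13,5),\ S^3/Q_{12};\\[2pt]
c=4:& L(7,1),\ L(11,2),\ L(13,3),\ L(14,3),\ L(15,4),\ L(16,7),\\
& L(17,5),\ L(18,5),\ L(19,7),\ L(21,8),\ S^3/Q_{16}.
\end{array}
\]
There is a smooth complex projective surface $S$ with ample canonical class and
\[p_g(S)=q(S)=0,\qquad K_S^2=c(M),\qquad \pi_1(S)\cong\pi_1(M).\]
Its Kuranishi space is smooth of dimension $10-2c(M)$. It is a fiber of a semistable degeneration whose dual complex is homeomorphic to a minimal spine of $M$.
\end{theorem}

By the census in \cite{Ma}, the list contains all closed orientable irreducible $3$-manifolds of complexity $3$ and all lens spaces of complexity $4$.

Which groups occur as $\pi_1$ for $p_g=0$ and given $K^2$ is one of the basic questions of the survey \cite{BCP}. Three of our eighteen pairs $(K^2,\pi_1)$ are known: $(3,\ZZ/6)$ and $(3,\ZZ/13)$ from quotients of fake projective planes \cite{CS}, and $(4,\ZZ/15)$ from product-quotient surfaces \cite{BCGP}. The other fifteen are not in the lists of \cite{BCP,BP}, and we have not found them elsewhere. Distinct pairs give distinct connected components of the moduli space. Adding the examples of orders $1,\dots,5$ and $8$ listed in \cite{BCP}, we see that every cyclic group of order at most $19$ occurs with $p_g=0$ and $1\le K^2\le4$.

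We now state the criterion. For a cyclic sequence of integers $s=(s_1,\dots,s_n)$, $n\ge3$, let $M(s)$ be the symmetric matrix given by
\[(M(s)a)_i=a_{i-1}+s_ia_i+a_{i+1}.\]
Call $s$ \textbf{anticanonical} if there is a smooth projective rational surface $Y$ with a cycle of smooth rational curves $D=D_1+\dots+D_n\in|-K_Y|$ such that $D_i^2=s_i$. Its \textbf{charge} $Q(s)=12-\sum(3+s_i)$ is the Euler number of $Y\setminus D$ and is nonnegative \cite{Fr2}.

\begin{definition}\label{pos}
A \textbf{positive structure} on $P$ consists of a positive integer $\kappa_e$ for every edge and an integer $s_i$ for every side, subject to the conditions below. Here $e(i)$ is the edge carrying the side $i$.
\begin{enumerate}
\item The three numbers $s_i$ on each edge add up to $-2$.
\item The sequence $s$ around each face $f$ is anticanonical. Put $M_f=M(s)$.
\item For each face there is a vector $a$ of positive rational numbers with $(M_fa)_i=\kappa_{e(i)}$.
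\end{enumerate}
The structure is \textbf{nondegenerate} if the following map is surjective, $n_f$ being the number of sides of $f$:
\[\delta:\QQ^E\to\bigoplus_f\QQ^{n_f}/M_f\QQ^{n_f},\qquad x\mapsto (x_{e(i)})_i .\]
\end{definition}

After multiplying all $\kappa$ and $a$ by one integer, we may assume that the vectors $a$ are integral.

\begin{theorem}\label{B}
Suppose $P$ has a nondegenerate positive structure. Then $X_P$ is the central fiber of a flat projective family over a disk whose other fibers $X_t$ are smooth, and:
\begin{enumerate}
\item $K_{X_t}$ is ample, $K_{X_t}^2=V$, $\chi(\cO_{X_t})=\chi(P)$ and $H^2(T_{X_t})=0$. If $P$ is $\QQ$-acyclic, then $p_g=q=0$.
\item After a base change the family has a semistable model with dual complex homeomorphic to $P$.
\item The quotient of $\pi_1(X_t)$ by the normal closure of the vanishing circles $\gamma_e$, $e\in E$, is $\pi_1(P)$.
\end{enumerate}
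\end{theorem}

The circles $\gamma_e$ satisfy explicit relations (Lemma \ref{milnor}), which kill them in all our examples. The charge plays the role of curvature, and it gives the following bound.

\begin{theorem}\label{C}
If $P$ has a positive structure, or if $X_P$ has any smoothing, then $V\le6\chi(P)$. Hence only finitely many such $P$ have a given Euler characteristic.
\end{theorem}

Several ingredients come from earlier work. The plane with four lines is Mikhalkin's pair of pants \cite{Mi}, and stable surfaces glued from one such plane are studied in \cite{FPR}. Our local smoothings at the points of $X_P$ that correspond to faces are the families of Gross, Hacking and Keel \cite{GHK}. Anticanonical cycles serve as positively curved points of integral affine surfaces there and in \cite{En}. Gluing prescribed local models is the method of logarithmic deformation theory \cite{Fr,KN,GS}. For normal surfaces with quotient singularities, smoothing under a vanishing $H^2$ is the method of Lee and Park \cite{LP}. Beauville \cite{Be} observed that rigid ample surfaces in Calabi--Yau threefolds have $p_g=0$; see also \cite{BFNP}. For a spine, $X_P$ can be viewed as an ample divisor on a union of copies of $\PP^3$ indexed by the tetrahedra, but we do not need to smooth that threefold.

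\section{Recollection on smoothing}

We work with complex spaces. A \emph{formal deformation} is a compatible sequence of flat deformations over the rings $\CC[t]/t^k$. Isomorphisms of formal deformations are required to be the identity modulo $t$. We write $T^0_X$ for the sheaf of derivations of $\cO_X$.

\subsection{Double curves}
Let $X$ be the germ $xy=0$ in $\CC^3_{x,y,z}$ and $C$ its double curve. Let $N$ be the tensor product of the normal bundles of $C$ in the two branches. Fix $\kappa\ge1$ and a nowhere vanishing section $\sigma=F(z)\,\partial_x\otimes\partial_y$ of $N$.

\begin{definition}
A formal deformation of $X$ has \textbf{leading term} $t^\kappa\sigma$ if, for some such coordinates, it is isomorphic to $xy=t^\kappa H(x,y,z,t)$ with $H(0,0,z,0)=F(z)$.
\end{definition}

This depends only on the deformation modulo $t^{\kappa+1}$. A vector field $\xi=\alpha x\partial_x+\beta y\partial_y+\eta\partial_z$ on $X$ acts on $N$ by the Lie derivative, and we put
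\begin{equation}\label{rho}
\rho(\xi)=\frac{L_\xi\sigma}{\sigma}=\Big(\eta\frac{F'}{F}-\alpha-\beta\Big)\Big|_C .
\end{equation}

\begin{lemma}\label{nc}
Any two formal deformations with leading term $t^\kappa\sigma$ are isomorphic. Every vector field with $\rho(\xi)=0$ extends to a vertical vector field on such a deformation.
\end{lemma}

\begin{proof}
A change of coordinates multiplies $x$ and $y$ by units, up to interchanging them, and $H$ then changes as the coefficient of a section of $N$. So we may fix the coordinates. Write $H=F+tH_0+xH_1+yH_2$. The equation becomes
\[(x-t^\kappa H_2)(y-t^\kappa H_1)=t^\kappa F\,U,\qquad U=1+(tH_0+t^\kappa H_1H_2)/F .\]
Dividing the first factor by $U$ gives an isomorphism with $xy=t^\kappa F(z)$.

If $\rho(\xi)=0$, then $\alpha+\beta-\eta F'/F=xh_1+yh_2$. Replace $\alpha$ by $\alpha-yh_2$ and $\beta$ by $\beta-xh_1$. This does not change $\xi$ on $X$, and now $\xi(xy-t^\kappa F)=(\alpha+\beta)(xy-t^\kappa F)$.
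\end{proof}

\subsection{Cycles of planes}
For $n\ge3$ let $\VV_n\subset\CC^n$ be the union of the coordinate planes $\CC^2_{x_i,x_{i+1}}$, $i\in\ZZ/n$. We use the following facts from \cite[Theorems 0.1, 0.2, \S2 and \S5]{GHK}.

\begin{theorem}[Gross--Hacking--Keel]\label{ghk}
Let $(Y,D)$ be a rational surface with an anticanonical cycle of length $n\ge3$ that supports an ample divisor. There is a flat affine family over the toric variety $\Spec\CC[\NE(Y)]$, with fiber $\VV_n$ over the origin and with smooth generic fiber. It is embedded by functions $\vartheta_1,\dots,\vartheta_n$ extending $x_1,\dots,x_n$. The torus $(\CC^*)^n$ acts on the family. The weight of $\vartheta_i$ is the $i$-th basis vector, and the weight of a monomial $z^{C}$ is $(C\cdot D_i)_i$. Formally along $\VV_n\cap\{x_i\ne0\}$ the family is
\[x_{i-1}x_{i+1}=z^{D_i}x_i^{-D_i^2}g_i,\]
where $g_i\equiv1$ modulo the maximal monomial ideal.
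\end{theorem}

\begin{corollary}\label{model}
Let $s$ be anticanonical, and let $a$ and $\kappa=M(s)a$ be vectors of positive integers. There is a flat affine family $t:\mathcal V\to\CC$ with central fiber $\VV_n$ and all other fibers smooth. Its leading term along the punctured $i$-th axis is
\[t^{\kappa_i}x_i^{-s_i}\,\partial_{x_{i-1}}\otimes\partial_{x_{i+1}}.\]
It is weighted homogeneous, with $\deg x_i=a_i$ and $\deg t=1$.
\end{corollary}

\begin{proof}
After a deformation we may assume that $Y\setminus D$ contains no $(-2)$-curve \cite[Proposition 4.1]{GHK2}. The divisor $L=\sum a_iD_i$ has $L\cdot D_i=\kappa_i>0$. By the Hodge index theorem and adjunction, a curve disjoint from $D$ would be a $(-2)$-curve. So $L$ is ample.

Pull back the family of Theorem \ref{ghk} by $z^C\mapsto\lambda(C)t^{L\cdot C}$, where $\lambda:\Pic Y\to\CC^*$ is a general character. The fiber at $t=1$ is smooth. The one-parameter subgroup $a$ of $(\CC^*)^n$ gives the grading, so all fibers with $t\neq0$ are smooth. The leading terms are the required ones multiplied by $c_i=\lambda(D_i)$.

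Let $m\in\ker M(s)\subset\ZZ^n$. The class $\sum m_iD_i$ has square zero and is orthogonal to $L$, so it vanishes. Thus
\begin{equation}\label{ker}
\ker M(s)=\Big\{m:\sum m_iD_i=0\text{ in }\Pic Y\Big\},
\end{equation}
and $\prod c_i^{m_i}=1$ for all such $m$. Since $M(s)$ is symmetric, $c$ lies in the image of the endomorphism of $(\CC^*)^n$ defined by $M(s)$. Rescaling the coordinates $x_j$ by $\mu_j$ multiplies $c_i$ by $\mu_{i-1}\mu_i^{s_i}\mu_{i+1}$. So we can make all $c_i$ equal to $1$.
\end{proof}

\subsection{From local models to a family}
Let $X$ be a compact complex space with a finite Stein cover $U_\alpha$. Suppose that each $U_\alpha$ is identified with an open subset of the central fiber of an affine algebraic family, its \emph{model}, which is flat over the $t$-line and smooth over $t\ne0$. Suppose also that the resulting formal deformations are locally isomorphic on the overlaps.

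Let $\Theta\subset T^0_X$ be the sheaf of vector fields that extend locally to vertical vector fields on these formal deformations. On $U_\alpha$ it is the reduction modulo $t$ of the vertical tangent sheaf of the model, so it is coherent.

\begin{lemma}\label{glue}
If $H^2(X,\Theta)=0$, there is a formal deformation of $X$ locally isomorphic to the models.
\end{lemma}

\begin{proof}
An automorphism of a formal model which is the identity modulo $t^k$ has the form $\exp(t^k\xi)$ with $\xi$ vertical. Call the class of $\xi$ in $\Theta$ its symbol. The symbol is additive and unchanged by conjugation. It vanishes exactly when the automorphism is the identity modulo $t^{k+1}$. By Cartan's Theorem B, every section of $\Theta$ on a Stein open subset of $U_\alpha$ is a symbol, for every $k\geq1$.

Choose local isomorphisms between the two models on a Stein cover of $U_\alpha\cap U_\beta$. If they agree modulo $t^k$, the symbols of their discrepancies form a $1$-cocycle. Since $H^1(U_\alpha\cap U_\beta,\Theta)=0$, we can correct them in order $k$ so that they agree modulo $t^{k+1}$. In the limit we get isomorphisms $\varphi_{\alpha\beta}$ on the whole overlaps.

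If the $\varphi_{\alpha\beta}$ satisfy the cocycle condition modulo $t^k$, the symbols of $\varphi_{\alpha\beta}\varphi_{\beta\gamma}\varphi_{\gamma\alpha}$ form a $2$-cocycle. It is a coboundary by assumption, so a correction in order $k$ gives the cocycle condition modulo $t^{k+1}$. The limit glues the models.
\end{proof}

\begin{lemma}\label{approx}
For every sufficiently large $l$, this formal deformation is congruent modulo $t^l$ to a flat proper analytic family $\mathcal X$ over a disk. Every germ of $(\mathcal X,t)$ at a point of $X$ is analytically isomorphic to the corresponding germ of a model. In particular the nearby fibers are smooth.
\end{lemma}

\begin{proof}
The formal deformation is induced by a formal arc in the base of a versal deformation of $X$ \cite{Gr}. Approximate this arc modulo $t^l$ by a convergent one \cite{Ar}.

There is an $h$ such that, for each of the finitely many models, $t^h$ lies in the Jacobian ideal defining the non-smooth locus of $t$. For $x\in X$, the congruence gives a solution modulo $t^l$ of the equations of a model in the ring $\widehat\cO_{\mathcal X,x}$. This ring is complete and has no $t$-torsion. If $l>2h$, Newton's lemma \cite[Lemme 1]{El} gives an exact solution congruent to the approximate one modulo $t^{l-h}$. The resulting map of complete local rings is an isomorphism modulo $t$, hence an isomorphism by flatness. By \cite{Ar} the two germs are analytically isomorphic over the $t$-line.
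\end{proof}

\section{Examples}

\subsection{The surface $X_P$}
Put $X=X_P$. Let $C_e\cong\PP^1$ be the normalization of the double curve corresponding to $e$. The $n_f$ marked points that correspond to the corners of a face $f$ are glued to one point $p_f$. On each plane, near such a point, we may choose coordinates which restrict to prescribed coordinates on the two lines. Hence $(X,p_f)\cong(\VV_{n_f},0)$, with the axes corresponding to the sides of $f$. Away from the points $p_f$ the surface has only double normal crossings. Direct images under finite maps to $X$ are omitted from the notation.

\begin{claim}\label{inv}
$X$ is a projective Gorenstein surface with $K_X$ ample, $K_X^2=V$ and $H^*(X,\cO_X)\cong H^*(P,\CC)$.
\end{claim}

\begin{proof}
The germ $\VV_n$ is Gorenstein, and $K_X$ pulls back to $\cO(-3+4)=\cO(1)$ on each plane. This gives the first assertions. Next, the sequence
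\[0\to\cO_X\to\bigoplus_v\cO_{\Pi_v}\to\bigoplus_e\cO_{C_e}\to\bigoplus_f\CC_{p_f}\to0\]
is exact. At $p_f$ one checks this monomial by monomial, the constants giving the cochain complex of a polygon. The three terms on the right have no higher cohomology, and their global sections form the cellular cochain complex of $P$.
\end{proof}

\subsection{The spines}
We recall the layered triangulation of $L(p,q)$, $q<p/2$ \cite{JR,Ma}. Start with the pair $\{q,p-2q\}$ and repeatedly subtract the smaller number from the larger one, until $\{1,2\}$ is reached. List the pairs in reverse order as $(u_j,w_j)$, $u_j<w_j$, for $j=1,\dots,V$.

The $j$-th tetrahedron has vertices labelled $0,u_j,w_j,u_j+w_j$. A triangle whose labels increase by $x$ and then by $y$ has \emph{type} $[x,y]$. Glue triangles of equal type, preserving the order of the vertices. Two triangles remain, of types $[u_V,w_V]$ and $[w_V,u_V]$. Glue them by the map that identifies their edges of length $p-2q$, preserving direction.

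The edges of the dual spine correspond to the triangles. Call them
\[A=[1,1],\quad B=[1,2],\ b=[2,1],\quad C=[u_2,w_2],\ c=[w_2,u_2],\]
together with $D=[u_3,w_3]$, $d=[w_3,u_3]$ when $V=4$. Call the last glued triangle $Z$. The boundary word of a face lists the triangles around an edge of the triangulation. For instance, $L(21,8)$ has the pairs $(1,2),(2,3),(3,5),(5,8)$, and the edges of lengths $1,2,3,5,8$ give the words
\[ABbA,\qquad AbCcB,\qquad BbcDdC,\qquad CcdZD,\qquad DdZZ.\]

For $S^3/Q_{4k}$ put $\zeta=e^{\pi i/k}$. Triangulate $S^3\subset\CC^2$ as the join of the polygons with vertices $u_i=(\zeta^i,0)$ and $w_j=(0,\zeta^j)$. The group is generated by $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$ and $(x,y)\mapsto(-y,x)$, and the quotient has $k$ tetrahedra. Denote the class of the triangle $u_iu_{i+1}w_j$ by $e_{i+j}$, with indices modulo $2k$. Then $u_iw_jw_{j+1}$ has class $e_{i+j+k}$. The faces of the spine are $e_0e_1\cdots e_{2k-1}$ and $e_me_{m+k}e_{m-1}e_{m+k-1}$ for $0\le m<k$.

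In all cases the triangulation has one vertex, so $P$ is homotopy equivalent to $M$ minus a point. Thus $P$ is $\QQ$-acyclic and $\pi_1(P)=\pi_1(M)$.

\subsection{Positive structures}
In the tables a bar denotes a minus sign. Increasing every starred entry of $s$ by one gives the boundary sequence of a toric surface, whose primitive ray vectors we denote by $v_i$. The pair $(Y,D)$ is obtained by blowing up one general point on each starred component. The only exception is the sequence $002$, which is realized by two rulings and the diagonal of $\PP^1\times\PP^1$.

The toric sequences that occur are, up to rotation and reflection,
\begin{gather*}
111,\quad 0000,\quad \1\100\1,\quad \1\1\1\1\1\1,\quad \1\10\1\1\2,\quad \1\2\1\1\1\1\2,\\
\1\2\2\1\2\1\1\2,\quad \1\1\2\3\1\2\3\1\1,\quad \1\3\1\3\1\2\2\1\2\2 .
\end{gather*}
Each reduces to $111$ or $0000$ by contracting entries $\1$.

The last column lists the equations $\sum m_i\kappa_{e(i)}=0$, where $m$ runs through a basis of $\ker M_f$ and a letter stands for its $\kappa$. By \eqref{ker}, the kernel consists of the vectors $m_i=\ell(v_i)$, with $\ell$ a linear form vanishing on the starred $v_i$. For $002$ it is spanned by $(1,1,-1)$. Nondegeneracy means that these equations, taken over all faces, are linearly independent.

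For a toric face the equations say that $\sum\kappa_{e(i)}v_i=0$. There is then a convex polygon with normals $v_i$ and lattice side lengths $\kappa_{e(i)}$. The lattice distances $a_i$ from a rational interior point to the sides satisfy condition (3) of Definition \ref{pos}. We therefore print $a$ only for non-toric faces.

\medskip
\noindent\textbf{Complexity 3.} The values of $\kappa$ are listed in the order $A,B,b,C,c,Z$, or $e_0,\dots,e_5$.

{\small
\begin{longtable}{llll}
face&$s$&$a$&equations\\
\head{L(6,1)}{3,2,2,2,2,3}
\row{ABCZZcbA}{\1\2\2\1\2\2^*\2^*\2}{10,8,8,10,5,3,3,5}{}
\row{AbB}{10^*0^*}{1,1,1}{}
\row{bBcC}{0000}{}{b=c,\ B=C}
\row{CcZ}{0^*0^*1}{1,1,1}{}
\head{L(9,2)}{4,5,4,4,5,6}
\row{ABbA}{000\1^*}{2,3,3,1}{A=b}
\row{AbCZZcB}{\1\2\2^*\2^*\1\2^*\2}{26,15,8,5,8,9,15}{}
\row{BbcC}{0000}{}{B=c,\ b=C}
\row{CcZ}{0^*0^*1}{2,1,3}{}
\head{L(10,3)}{4,4,4,5,4,6}
\row{ABCcbA}{\1\1\1\1\1\2^*}{3,6,7,6,3,1}{A+B=b+c}
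\row{AbB}{111}{}{A=b=B}
\row{BcZZCb}{\2^*\1\2^*\1\1\2^*}{3,4,5,12,13,6}{}
\row{CcZ}{0^*0^*1}{1,2,3}{}
\head{L(11,3)}{4,5,4,3,3,3}
\row{ABbA}{000\1^*}{2,3,3,1}{A=b}
\row{AbCcB}{\1\1\1^*\1^*\1}{2,4,6,5,2}{}
\row{BbcZZC}{\1\1\2^*\2^*\1\2^*}{8,8,4,3,5,5}{}
\row{CcZ}{111}{}{C=c=Z}
\head{L(12,5)}{4,6,4,4,6,6}
\row{ABbA}{000\1^*}{3,2,3,2}{A=b}
\row{AbCZcB}{\1\2^*\1\2^*\2^*\2^*}{15,13,15,6,3,6}{}
\row{BbcC}{0000}{}{B=c,\ b=C}
\row{CcZZ}{\1^*000}{2,3,4,3}{c=Z}
\head{L(13,5)}{2,3,2,3,2,2}
\row{ABbA}{000\1^*}{1,1,2,1}{A=b}
\row{AbCcB}{\1\1\1^*\1^*\1}{3,3,2,2,2}{}
\row{BbcZC}{\1^*\1^*\1\1\1}{1,3,4,3,1}{}
\row{CcZZ}{00\1^*0}{1,1,1,2}{c=Z}
\head{S^3/Q_{12}}{4,4,4,6,6,6}
\row{e_0e_1\cdots e_5}{\1\2^*\1\2^*\2^*\2^*}{15,13,15,6,3,6}{}
\row{e_0e_3e_5e_2}{\1^*00\1^*}{2,4,4,2}{}
\row{e_1e_4e_0e_3}{0000}{}{e_0=e_1,\ e_3=e_4}
\row{e_2e_5e_1e_4}{0000}{}{e_1=e_2,\ e_4=e_5}
\hline
\end{longtable}}

\noindent\textbf{Complexity 4.} The order is $A,B,b,C,c,D,d,Z$, or $e_0,\dots,e_7$.

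{\small\setlength{\tabcolsep}{4pt}
\begin{longtable}{llll}
face&$s$&$a$&equations\\
\head{L(7,1)}{5,5,5,4,4,4,4,4}
\row{ABCDZZdcbA}{\1\3\1\3\1\2\3^*\1\3^*\2}{10,12,31,23,42,23,8,5,1,3}{}
\row{AbB}{111}{}{A=b=B}
\row{bBcC}{00\1^*\1^*}{4,4,1,1}{}
\row{cCdD}{0000}{}{c=d,\ C=D}
\row{DdZ}{111}{}{D=d=Z}
\head{L(11,2)}{7,7,4,4,4,4,4,4}
\row{ABbA}{00\1^*0}{4,3,3,4}{A=B}
\row{AbCDZZdcB}{\2^*\1\2\3\1\2\3\1\2^*}{21,36,19,6,3,1,3,12,13}{}
\row{BbcC}{00\1^*0}{1,3,3,4}{b=C}
\row{cCdD}{0000}{}{c=d,\ C=D}
\row{DdZ}{111}{}{D=d=Z}
\head{L(13,3)}{4,4,4,5,4,4,5,6}
\row{ABCcbA}{\1\1\1\1\1\2^*}{3,6,7,6,3,1}{A+B=b+c}
\row{AbB}{111}{}{A=b=B}
\row{BcDZZdCb}{\2\1\2\2^*\1\2\1\2}{11,15,8,5,8,9,15,11}{B+2c+D=Z+d+C}
\row{CcdD}{0000}{}{C=d,\ c=D}
\row{DdZ}{0^*0^*1}{2,1,3}{}
\head{L(14,3)}{7,8,7,15,14,3,2,5}
\row{ABbA}{000\1^*}{4,6,4,1}{A=b}
\row{AbCcB}{\1\100\1}{}{C=A+B,\ c=A+b}
\row{BbcDZZdC}{\1\1\2\1\2\2\1\2}{}{B+b=D+2Z+d,}
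\row{}{}{}{b+c+D=Z+2d+C}
\row{CcdD}{00\1^*\1^*}{1,4,13,11}{}
\row{DdZ}{002}{1,2,1}{Z=D+d}
\head{L(15,4)}{2,2,2,7,7,2,2,2}
\row{ABCcbA}{\1\2^*0\1\2^*\2}{7,6,7,1,1,3}{}
\row{AbB}{111}{}{A=b=B}
\row{BcDdCb}{\1\1\1\1\1\1}{}{B-d=C-c=D-b}
\row{CcdZZD}{\10\2^*\1\2\2^*}{1,7,6,7,3,1}{}
\row{DdZ}{111}{}{D=d=Z}
\head{L(16,7)}{2,3,2,2,3,2,3,3}
\row{ABbA}{000\1^*}{1,1,2,1}{A=b}
\row{AbCDZdcB}{\1\2\2\1\2\2^*\2^*\2}{10,8,8,10,4,1,1,4}{}
\row{BbcC}{0000}{}{B=c,\ b=C}
\row{cCdD}{0000}{}{c=d,\ C=D}
\row{DdZZ}{\1^*000}{1,1,2,2}{d=Z}
\head{L(17,5)}{4,6,4,4,6,6,6,5}
\row{ABbA}{000\1^*}{3,2,3,2}{A=b}
\row{AbCDdcB}{\1\2\1\2^*\1\1\2}{9,7,9,6,9,9,6}{d+c=A+b+C}
\row{BbcC}{0000}{}{B=c,\ b=C}
\row{cCdZZD}{\1\1\2^*\1\1\1}{7,4,1,4,8,9}{c+C=2Z}
\row{DdZ}{110^*}{2,3,1}{D=d}
\head{L(18,5)}{6,7,6,13,12,8,5,9}
\row{ABbA}{000\1^*}{3,5,4,1}{A=b}
\row{AbCcB}{\1\100\1}{}{C=A+B,\ c=A+b}
\row{BbcDdC}{\1\1\1\1\1\1}{}{B-D=d-b=c-C}
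\row{CcdZZD}{\1\1\1\2^*\1\1}{10,10,12,7,11,13}{c+d=Z+D}
\row{DdZ}{0^*0^*1}{1,4,4}{}
\head{L(19,7)}{4,5,4,4,5,10,7,7}
\row{ABbA}{000\1^*}{2,3,3,1}{A=b}
\row{AbCDdcB}{\1\2\1\1\1\1\2}{}{D+C=A+B+c,}
\row{}{}{}{d+c=A+b+C}
\row{BbcC}{0000}{}{B=c,\ b=C}
\row{cCdZD}{\1^*\1^*\1\1\1}{9,13,8,2,1}{}
\row{DdZZ}{00\1^*0}{4,5,3,5}{d=Z}
\head{L(21,8)}{2,3,2,4,4,3,2,2}
\row{ABbA}{000\1^*}{1,1,2,1}{A=b}
\row{AbCcB}{\1\1\1^*0\1}{3,2,1,3,3}{c=A+b}
\row{BbcDdC}{\1\1\1\1\1\1}{}{B-D=d-b=c-C}
\row{CcdZD}{0\1^*\1\1\1}{3,1,2,3,3}{C=d+Z}
\row{DdZZ}{00\1^*0}{1,1,1,2}{d=Z}
\head{S^3/Q_{16}}{2,2,2,2,3,3,3,3}
\row{e_0e_1\cdots e_7}{\1\2\2\1\2\2^*\2^*\2}{10,8,8,10,4,1,1,4}{}
\row{e_0e_4e_7e_3}{\1^*00\1^*}{1,2,2,1}{}
\row{e_1e_5e_0e_4}{0000}{}{e_0=e_1,\ e_4=e_5}
\row{e_2e_6e_1e_5}{0000}{}{e_1=e_2,\ e_5=e_6}
\row{e_3e_7e_2e_6}{0000}{}{e_2=e_3,\ e_6=e_7}
\hline
\end{longtable}}

\begin{claim}\label{tables}
Each block of the tables is a nondegenerate positive structure.
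\end{claim}

\begin{proof}
Condition (2) was explained above. For (1), add the three entries of $s$ attached to each letter. For (3), substitute $\kappa$ into the equations of the toric faces, and compute $a_{i-1}+s_ia_i+a_{i+1}$ on the other faces. For example, on the face $AbCcB$ of $L(21,8)$ this gives $(2,2,4,4,3)$, as required.

In complexity $3$ the equations can be solved one after another, each for a new letter. In complexity $4$ there are always six equations, and they express the eight values through two of them. These two are $A,C$ for $p=7,13,15$; $A,b$ for $p=11$; $A,B$ for the other lens spaces; and $e_0,e_4$ for $Q_{16}$. So the equations are independent.
\end{proof}

\section{Smoothing}

Fix a nondegenerate positive structure on an arbitrary $P$, and put $X=X_P$.

\subsection{Obstruction mapping}
Let $N_e\cong\cO_{\PP^1}(2)$ be the tensor product of the normal bundles of the two lines glued to $C_e$. By condition (1) it has a meromorphic section $\sigma_e$ with order $-s_i$ at the point corresponding to each side $i$ on $e$, and with no other zeros or poles. This section is unique up to a scalar.

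In coordinates $(X,p_f)\cong(\VV_n,0)$ we have, on the $i$-th axis,
\[\sigma_{e(i)}=c_i\,u_i(x_i)\,x_i^{-s_i}\,\partial_{x_{i-1}}\otimes\partial_{x_{i+1}},\qquad c_i\in\CC^*,\quad u_i(0)=1 .\]
Let $G_f$ be the cokernel of the endomorphism of $(\CC^*)^{n_f}$ defined by $M_f$. Letting the scalars in the $\sigma_e$ vary and taking the classes of the vectors $c$, we get the obstruction mapping
\[O:(\CC^*)^E\to\prod_fG_f .\]

\begin{claim}\label{sigma}
The sections $\sigma_e$ and the coordinates at the points $p_f$ can be chosen so that all $c_i$ and $u_i$ equal $1$.
\end{claim}

\begin{proof}
The map $O$ is a translate of a homomorphism of tori with differential $\delta\otimes\CC$. So it is surjective, and we choose the scalars in $O^{-1}(1)$. Rescaling the coordinates, as in Corollary \ref{model}, gives $c_i=1$. Finally replace $x_{i+1}$ by $x_{i+1}/u_i(x_i)$. This removes $u_i$. It does not affect the expressions on the other axes, since $x_i$ vanishes there.
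\end{proof}

We now prescribe the local models. At $p_f$ take the family of Corollary \ref{model}, in the coordinates of Claim \ref{sigma}. At any other point of $C_e$, choose coordinates with $\sigma_e=\partial_x\otimes\partial_y$ and take $xy=t^{\kappa_e}$. At smooth points take the trivial family. Along $C_e$, away from the points $p_f$, every model has leading term $t^{\kappa_e}\sigma_e$. By Lemma \ref{nc} the models are locally isomorphic on the overlaps.

\subsection{Vanishing of $H^2$}

\begin{lemma}\label{T0}
$H^2(X,T^0_X)=0$.
\end{lemma}

\begin{proof}
Let $D_v\subset\Pi_v$ be the union of the four lines, and $R_e\subset C_e$ the three marked points. A vector field on $X$ is a collection of logarithmic vector fields on the planes that agree on the double curves. So there is an exact sequence
\[0\to T^0_X\to\bigoplus_vT_{\Pi_v}(-\log D_v)\to\bigoplus_eT_{C_e}(-R_e)\to0 .\]
For surjectivity at $p_f$, note that $\varphi(x_i)x_i\partial_{x_i}$ on the plane $\CC^2_{x_i,x_{i+1}}$ vanishes on the other axis.

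We have $H^1(T_{C_e}(-R_e))=H^1(\cO_{\PP^1}(-1))=0$. The sequence
\[0\to T_{\PP^2}(-\log D_v)\to T_{\PP^2}\to\cO_{\PP^1}(1)^{\oplus4}\to0\]
gives $H^2(T_{\Pi_v}(-\log D_v))=0$. The lemma follows.
\end{proof}

Formula \eqref{rho}, applied to the sections $\sigma_e$, defines an $\cO_X$-linear map $\rho:T^0_X\to\bigoplus_e\cO_{C_e}$ away from the points $p_f$. A vector field at $p_f$ preserves each branch, so it has the form $\xi=\sum\alpha_ix_i\partial_{x_i}$. On the $i$-th axis
\begin{equation}\label{rho2}
\rho(\xi)=-(\alpha_{i-1}+s_i\alpha_i+\alpha_{i+1}).
\end{equation}
Thus $\rho$ is defined on all of $X$.

\begin{lemma}\label{H2}
Let $\Theta\subset T^0_X$ be a coherent subsheaf that contains $\ker\rho$ away from the points $p_f$. Then $H^2(X,\Theta)=0$.
\end{lemma}

\begin{proof}
The map $\rho$ is surjective away from the points $p_f$. At $p_f$ its image consists of the tuples $(\varphi_i(x_i))$ with $(\varphi_i(0))\in M_f\CC^{n_f}$. Indeed, \eqref{rho2} shows that this condition is necessary, and constant $\alpha_i$ give all the allowed constant terms. If $\varphi(0)=0$, the field $-\varphi(x_i)x_{i+1}\partial_{x_{i+1}}$ gives $\varphi$ on the $i$-th axis and zero on the others. So the sequence
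\[0\to\operatorname{im}\rho\to\bigoplus_e\cO_{C_e}\to\bigoplus_f\CC^{n_f}/M_f\CC^{n_f}\to0\]
is exact. Hence $H^1(\operatorname{im}\rho)=\operatorname{coker}(\delta\otimes\CC)=0$. Together with Lemma \ref{T0} this gives $H^2(\ker\rho)=0$.

The subsheaf $\Theta\cap\ker\rho$ has finite colength in $\ker\rho$, so its $H^2$ vanishes too. The quotient of $\Theta$ by this subsheaf is supported on curves. Therefore $H^2(\Theta)=0$.
\end{proof}

\subsection{Smoothing}

\begin{proof}[Proof of Theorem \ref{B}, except for \textup{(3)}]
By Lemma \ref{nc}, the sheaf $\Theta$ of our local models satisfies the hypothesis of Lemma \ref{H2}. Lemmas \ref{glue} and \ref{approx}, with $l$ larger than all $\kappa_e$, give a family $\mathcal X$ with smooth fibers $X_t$.

By Claim \ref{inv}, the relative dualizing sheaf is a line bundle which is ample on the central fiber, hence on all fibers after shrinking the disk. The values of $K^2$ and $\chi$ follow from flatness. The vanishing of $p_g$ and $q$ follows from semicontinuity.

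The vertical tangent sheaf of $\mathcal X$ has no $t$-torsion, so it is flat over the disk. Its restriction to $X$ is a subsheaf of $T^0_X$. Since $\mathcal X$ has leading terms $t^{\kappa_e}\sigma_e$, Lemmas \ref{nc} and \ref{H2} show that this restriction has no $H^2$. Semicontinuity gives $H^2(T_{X_t})=0$. This proves (1).

For (2), make the weighted blow-up of $\mathcal X$ at each $p_f$, using the grading of the model $\mathcal V$. Locally this is $((\mathcal V\setminus0)\times\CC_\tau)/\CC^*$, and the map to the disk is $t\tau$. The exceptional divisor is $Y'=\Proj\cO(\mathcal V)$. It meets the planes along the cycle $D'=\Proj\cO(\VV_n)$ of $n=n_f$ rational curves.

A slice to the $\CC^*$-action at a point of the $i$-th axis of $\mathcal V$ is a smoothing of a node, with an action of the finite stabilizer preserving the branches. In equivariant coordinates it is $xy=t^{\kappa_i}$. At all other points of $\mathcal V\setminus0$ the function $t$ is smooth, and the stabilizer fixes the fiber pointwise. Hence the blown-up family is toroidal, with reduced central fiber.

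Its dual complex is $P$ with each face coned off from a new central vertex. By the combinatorial semistable reduction theorem \cite{KKMS}, a base change and a toroidal modification give a semistable model, whose dual complex is a subdivision of this one.
\end{proof}

\section{Prospects and some calculations}

\subsection{The fundamental group}
Let $F_f\subset X_t$ be the Milnor fiber at $p_f$. The link of $\VV_n$ is a cycle of $3$-spheres, each meeting its two neighbors in a Hopf link. Smoothing along these circles shows that $\partial F_f$ is a torus bundle over a circle. As a fiber we may take the torus on which $|x_i|$ and $|x_{i+1}|$ are constant.

Let $\gamma_i$ be the vanishing circle of the $i$-th axis, oriented so that $(x_{i-1},x_i,x_{i+1})$ have winding numbers $(-1,0,1)$. In $X_t$ it is freely homotopic to $\gamma_{e(i)}^{\pm1}$, where $\gamma_e$ is the vanishing circle of $C_e$.

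\begin{lemma}\label{milnor}
The group $\pi_1(F_f)$ is abelian and generated by the $\gamma_i$, and
\[\gamma_{i-1}+s_i\gamma_i+\gamma_{i+1}=0\quad\text{for all }i\in\ZZ/n.\]
\end{lemma}

\begin{proof}
By homogeneity, $F_f$ is homotopy equivalent to the fiber $\{t=1\}=Y'\setminus D'$ of $\mathcal V$. We saw that $(Y',D')$ is toroidal. Its toric resolution is a smooth projective surface $\tilde Y$ with a cycle $\tilde D$ of rational curves.

The pullback $H$ of an ample divisor supported on $D'$ is nef and big. By adjunction, $K_{\tilde Y}+\tilde D$ has degree zero on each component of $\tilde D$. So $K_{\tilde Y}\cdot H=-\tilde D\cdot H<0$, and $\tilde Y$ is birationally ruled. The Albanese map contracts $\tilde D$, which supports the big divisor $H$, so it is constant. Thus $\tilde Y$ is rational, hence simply connected.

It follows that $\pi_1(F_f)$ is normally generated by the meridians of $\tilde D$. The boundary of a tubular neighborhood of the cycle $\tilde D$ is a torus bundle whose fiber group contains all these meridians. Along the component $\Proj\CC[x_i,x_{i+1}]$, its fiber is homotopic to the torus described above. So $\pi_1(F_f)$ is normally generated by the image of the fiber group of $\partial F_f$.

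Since $F_f$ is a Stein surface with boundary, $\pi_1(\partial F_f)\to\pi_1(F_f)$ is onto. The image of the fiber group is therefore normal, and so it is the whole group. It is abelian and generated by any two consecutive $\gamma_i$.

Near the $i$-th axis, $x_{i-1}x_{i+1}$ equals $t^{\kappa_i}x_i^{-s_i}$ times a function close to $1$. The winding numbers of $(x_{i-1},x_i,x_{i+1})$ are therefore $(0,1,-s_i)$ along $\gamma_{i-1}$ and $(s_i,-1,0)$ along $\gamma_{i+1}$. Their sum is $-s_i(-1,0,1)$, which is the stated relation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\textup{(3)}]
Let $\Pi_v^\circ$ be the complement in $\Pi_v$ of a regular neighborhood of the four lines. Along the double curves the family is $xy=t^{\kappa_e}$. So the complement of the $F_f$ in $X_t$ is obtained by gluing the $\Pi^\circ_v$ along circle bundles over the curves $C_e$ with three disks removed.

The group $\pi_1(\Pi^\circ_v)$ is generated by the meridians of the lines, and these are the $\gamma_e$. After killing them, the fundamental group of the complement becomes that of the $1$-skeleton of $P$. The base circle of $\partial F_f$ maps to the attaching loop of $f$. By Lemma \ref{milnor}, killing the $\gamma_e$ also kills $\pi_1(F_f)$. Van Kampen's theorem now gives $\pi_1(P)$.
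\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Claim \ref{tables} and Theorem \ref{B} we obtain a surface $S=X_t$ with the stated numerical invariants and degeneration. Since $H^0(T_S)=H^2(T_S)=0$, its Kuranishi space is smooth of dimension $-\chi(T_S)=10-2V$. It remains to show that all $\gamma_e$ are trivial in $\pi_1(S)$.

Say that an edge, or a side on it, \emph{dies} if its $\gamma_e$ is trivial. By Lemma \ref{milnor}, if two consecutive sides of a face die, then all its sides die. We first find one face all of whose sides die.

Suppose the block contains the face $ABbA$. This square has a single entry $\1$, and the relations of Lemma \ref{milnor} kill that side and the opposite one. One of these two is $A$. The edge $A$ occupies two consecutive sides, so $A,B,b$ all die.

Each remaining block contains a face with $\det M_f=\pm1$, so that $\pi_1(F_f)=1$. These faces are:
\[
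\begin{array}{c|ccccccc}
M&L(6,1)&L(10,3)&L(7,1)&L(13,3)&L(15,4)&S^3/Q_{12}&S^3/Q_{16}\\ \hline
f&AbB&CcZ&bBcC&DdZ&ABCcbA&e_0e_3e_5e_2&e_0e_4e_7e_3
\end{array}
\]

In every block, the boundary words show that the other faces can be ordered so that each has two consecutive sides on edges of earlier faces. So all edges die, and $\pi_1(S)=\pi_1(P)=\pi_1(M)$.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem \ref{C}]
The polyhedron has $V+\chi(P)$ faces and $6V$ sides. For a positive structure $\sum s_i=-4V$. Summing the charges gives the Gauss--Bonnet formula
\begin{equation}\label{GB}
\sum_fQ_f=12(V+\chi(P))-18V+4V=12\chi(P)-2V .
\end{equation}
The left side is nonnegative, so $V\le6\chi(P)$.

Now let $X_t$ be any smoothing of $X_P$. Noether's formula and Claim \ref{inv} give $e(X_t)=12\chi(P)-V$, so it suffices to show that $e(X_t)\ge V$. Cut $X_t$ into the $\Pi^\circ_v$, the parts near the double curves, and the Milnor fibers $F_f$. Each $\Pi_v^\circ$ contributes $1$. Near a double curve the family is locally $xy=G(z,t)$. This part contributes the number of zeros of $G(\cdot,t)$, which is nonnegative.

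Choose the Milnor spheres to avoid the zeros of the leading coefficients of the functions $G$. Then $\partial F_f$ is again a torus bundle over a circle, so $\pi_1(F_f)$ is solvable. The Stein surface $F_f$ is homotopy equivalent to a finite connected $2$-complex. If $e(F_f)<0$, its fundamental group would have a presentation with at least two more generators than relations. Such a group has a finite index subgroup mapping onto a nonabelian free group \cite{BaP}, a contradiction. So $e(F_f)\ge0$ and $e(X_t)\ge V$.

Finally, there are only finitely many special polyhedra with a given number of vertices.
\end{proof}

\subsection{What is left open}
The method cannot give $p_g=0$ with $K^2\ge5$, where the recent simply connected examples of Szab\'o \cite{Sz} lie. Indeed, $\Pic Y$ has rank $n-2+Q$, so $M_f$ has corank at least $2-Q_f$. By \eqref{GB} the target of $\delta$ has dimension at least $4V-10\chi(P)$. Since $0\ne\kappa\in\ker\delta$, surjectivity forces $V<5\chi(P)$. We do not know which degenerate positive structures come from smoothings.

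The three remaining manifolds of complexity $4$, which have nonabelian fundamental groups of order $24$, are not covered by Theorem \ref{A}. Theorem \ref{C} is a statement about special polyhedra, and does not bound the arbitrary combinatorial constructs of \cite{So}. In particular the dunce hat is not special, and we make no claim about the surface built from it.

On the other hand, Theorem \ref{B} does not require $P$ to embed in a $3$-manifold. Running the criterion over all $\QQ$-acyclic special polyhedra with at most four vertices may well produce further surfaces with $p_g=0$.

\end{document}
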